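\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\title[Minimal compactifications of moduli schemes]{Pluricanonical sheaves on minimal compactifications of moduli schemes of polarized manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{setup}[lemma]{Set-up}
\newtheorem*{conventions}{Conventions}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\oD}{\overline{\mathcal D}}
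\newcommand{\oP}{\overline{\mathcal P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BL}{{\mathbb L}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\red}{{\rm red}}
\newcommand{\gr}{{\rm gr}^0_F}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Fr}{{\rm Fr}}
\begin{document}
\begin{abstract}
Let $P$ be a connected component of the moduli scheme of numerically polarized manifolds with semiample canonical sheaf. We construct a projective compactification $\overline P$ of the scheme $P$, nilpotents included, on which the natural extension of $\det(f_*\omega^\nu)$ is ample for sufficiently divisible $\nu$ and semiample for every $\nu\geq 2$. The direct images themselves descend to this minimal compactification. They form a finitely generated algebra of nef locally free sheaves on a proper Deligne--Mumford stack with coarse space $\overline P$.

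The main tool is a rigidity property, proved with periods of roots of pluricanonical forms: if $f_*\omega^\nu$ is trivial along a complete curve, then it is trivial on all infinitesimal neighbourhoods of that curve.
\end{abstract}
\maketitle
\tableofcontents

For a semistable family $h:S\to C$ over a non-singular curve, the sheaves $h_*\omega_{S/C}^\nu$ are determined by the smooth part of $h$. This prescribes how pluricanonical direct images should behave at the boundary of a moduli space, and an extension obeying the prescription is called natural. For canonically polarized manifolds, and for polarized manifolds with torsion canonical sheaf, Viehweg \cite[Theorems 5 and 6]{V10} compactified the reduced moduli scheme so that finitely many of the determinants $\lambda_\nu$ have natural extensions. These are nef, and ample with respect to the open part. The direct images extend to a finite covering of a suitably blown up compactification \cite[Theorem 1]{V10}. He left open whether one can keep the nilpotents, whether the other Kodaira dimensions can be treated, and whether the extension is semiample.

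We answer the three questions affirmatively. We also show that no blowing up is needed for the direct images: all of them are defined over the compactification on which the determinant is ample.

Let $\mathfrak P_h$ be the functor of smooth projective families $f:X\to T$ with connected fibres and $f$-semiample $\omega_{X/T}$, together with an $f$-ample sheaf $L$ with Hilbert polynomial $h$, taken up to fibrewise numerical equivalence. Let $P_h$ be its coarse moduli scheme \cite{V95}.

For the degenerations we use the following terms. A flat projective morphism $f:X\to S$ with connected semi-log canonical fibres of pure dimension $n\geq1$ is \emph{good} if:
\begin{enumerate}
\item[(a)] the sheaves $\omega_{X/S}^{[k]}$, $k\in\Z$, are flat and commute with base change;
\item[(b)] the sheaves $\sF^{(k)}=f_*\omega_{X/S}^{[k]}$, $k\geq1$, are locally free and commute with base change;
\item[(c)] for some $m>0$ the sheaf $\omega_{X/S}^{[m]}$ is invertible and $f$-generated.
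\end{enumerate}
The families in $\mathfrak P_h$ are good \cite[Section 6.4]{V95}. Put $\lambda_k=\det\sF^{(k)}$ and $X^c={\rm Proj}_S\bigoplus\sF^{(k)}$. Given a fibre $X_s$, take a dlt model of its normalization, with the conductor as boundary. The images in $X_s^c$ of its components and log canonical centres are the \emph{centres} of $X_s$. A minimal such stratum $Z$ over a centre $W$, with its different $\Delta_Z$, is a \emph{source}. We call $W$ and $Z$ \emph{$\nu$-visible} if some section of $\omega_{X_s}^{[\nu]}$ vanishes on all centres strictly contained in $W$, but not on $W$.

\begin{main}\label{T1}
Let $P$ be a connected component of $P_h$. There exist a projective scheme $\overline P$ containing $P$ as a schematically dense open subscheme, a proper Deligne--Mumford stack $\oP$ with coarse space $\overline P$, and a finitely generated graded algebra $\bigoplus_{\nu\geq0}\sF^{(\nu)}$ of nef locally free sheaves on $\oP$, with:
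\begin{enumerate}
\item[i.] For a family $(f:X\to T,L)$ parametrized by $P$, the moduli map lifts to a morphism $T\to\oP$ under which the algebra pulls back to $\bigoplus f_*\omega_{X/T}^\nu$.
\item[ii.] If $T$ is dense in a non-singular curve $C$ and $f$ extends to a semistable family $h:S\to C$, then this morphism extends to $C$, and the identification in {\rm i)} extends to one with $\bigoplus h_*\omega_{S/C}^\nu$.
\item[iii.] For some $m_0>0$ the sheaf $\lambda_\nu\in\Pic(\overline P)_\Q$ is ample for all multiples $\nu>0$ of $m_0$.
\item[iv.] For every $\nu\geq2$ with $\sF^{(\nu)}\neq0$ the sheaf $\lambda_\nu$ is semiample. It contracts $\overline P$ to a compactification $\overline P_\nu$ of the scheme $P$ on which it is ample.
\item[v.] If $f$ extends to a good family over a non-singular curve $C$, the set of crepant birational classes of the sources of $X_c$ depends only on the image of $c$ in $\overline P$. It determines this point up to finitely many choices.
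\end{enumerate}
\end{main}

In particular $\oP$ carries a flat family of canonical models. Being a quotient stack, it has a finite flat covering by a projective scheme \cite{KV}. So one covering of $\overline P$, with a splitting trace map, does for all $\nu$ what the covering in \cite[Theorem 1]{V10} does for finitely many. The moduli schemes in \cite[Theorems 5 and 6]{V10} are quasi-finite over $P_h$, and by Zariski's main theorem they have compactifications finite over those in Theorem~\ref{T1}.

The range $\nu\geq2$ in iv) is optimal. Let $B$ be a double covering of a fixed elliptic curve with two moving branch points, let $B'$ be another elliptic curve, and divide $B\times B'$ by the involution which acts on $B'$ as a translation. These surfaces vary in moduli, but their unique $2$-form has constant norm, so $\lambda_1$ has degree zero. Nor can ``nef'' be replaced by ``semiample'' for the sheaves $\sF^{(\nu)}$, since the dualizing sheaf of the universal stable curve of genus $g\geq3$ is not semiample \cite{Kee}.

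Theorem~\ref{T1} rests on a statement about families. Its base need not be normal or reduced. This matters, since in characteristic zero semiampleness does not descend from the normalization.

\begin{main}\label{T2}
Let $f:X\to S$ be a good family over a projective scheme, with klt fibres over a dense subset, and let $\nu\geq2$.
\begin{enumerate}
\item[i.] $\lambda_\nu$ is semiample. Let $\phi_\nu$ be the contraction which it defines.
\item[ii.] The set of crepant birational classes of $\nu$-visible sources is constant on each fibre of $\phi_\nu$. A subset of $S$ over which only finitely many such classes occur has finite image under $\phi_\nu$.
\item[iii.] Let $S\to T$ be a morphism to a projective scheme, with $\lambda_\nu$ numerically trivial on the fibres. Then, \'etale locally on $T$, the sheaf $\sF^{(\nu)}$ is trivial on a finite \'etale covering of $S$.
\end{enumerate}
\end{main}

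In the canonically polarized case part ii) gives a bound independent of $h$.

\begin{main}\label{T3}
Let $\overline M_h$ be the schematic closure of the moduli scheme of canonically polarized $n$-folds with Hilbert polynomial $h$ in the moduli scheme of stable varieties. On $\overline M_h$ the sheaf $\lambda_\nu$ is semiample for all $\nu\geq2$, and ample for all $\nu\geq\nu_0(n)$, where $\nu_0(n)$ depends only on $n$.
\end{main}

Parts of Theorem~\ref{T1} are known in the two extreme Kodaira dimensions. For canonically polarized manifolds, i)--iii) hold on the moduli stack of stable varieties \cite{K23,F18}, with $m_0$ depending on $h$; see also \cite{KP,PX}. In Kodaira dimension zero, where the sheaves have rank at most one, Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT} compactified the normalized moduli space so that the Hodge bundle is ample. They also mention v), in this case, as a prediction of Shokurov. We use their b-semiampleness theorem in Proposition~\ref{var}. In arbitrary Kodaira dimension, Birkar \cite{B22} compactifies moduli after adding a divisor to the data. For klt varieties, quasi-projectivity is studied by Hattori \cite{Hat} and Jiang \cite{Jia}.

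To produce sections we use the next criterion. Given a nef invertible sheaf $L$, call a closed subscheme \emph{null} if $L$ has degree zero on all its curves. The \emph{class} of a point is the set of points joined to it by chains of null curves.

\begin{main}\label{T4}
A nef invertible sheaf $L$ on a projective scheme $S$ is semiample if and only if:
\begin{enumerate}
\item[(A)] every subvariety on which $L$ is not big is covered by null curves;
\item[(B)] the Zariski closure of every class is null;
\item[(C)] $L$ is torsion on every null closed subscheme of dimension one.
\end{enumerate}
\end{main}

This is a variant of a criterion of Hu, Liu and Shen \cite{HLS}, which also allows nilpotents. They assume a closed algebraic equivalence relation, and that a fixed power of $L$ is trivial on an analytic neighbourhood of each class. We prove the form stated here in Section~\ref{crit}. The induction follows the pattern of \cite{Kee}, \cite{B17} and \cite{HLS}, and the infinitesimal step is Bott's vanishing argument for partial connections.

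Section~\ref{per} contains the rigidity property. It combines the Du Bois--Jarraud method of lifting cohomology classes with an analogue of the period coordinates for pluri-differentials on curves. For Hodge line bundles, triviality near null subvarieties goes back to Green, Griffiths and Robles and to \cite{BFMT}. Sections~\ref{src} and~\ref{pos} describe $\sF^{(\nu)}$ along the boundary. The use of sources and pluricanonical representations to bound monodromy is taken from \cite{BFMT}, and Proposition~\ref{var} is modelled on \cite{Kaw}. The theorems are put together in Sections~\ref{pf2} and~\ref{pf1}.

\begin{conventions}
Schemes are of finite type over $\C$, and varieties are integral. A \emph{contraction} is a proper morphism $\phi$ with $\phi_*\sO=\sO$. A morphism to a separated scheme which is constant on its fibres factors through it. Inverse limits of finite dimensional vector spaces are exact; we use this without comment. A pair $(Z,\Delta)$ with $\Delta\geq0$ is \emph{locally stable} over a non-singular variety if, locally on the base, it stays log canonical after adding the pullback of any reduced simple normal crossing divisor. It is then flat with semi-log canonical fibres, and conversely \cite[Chapter 4]{K23}.
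\end{conventions}

\section{A criterion for semiampleness}\label{crit}

\begin{lemma}\label{curves}
Let $\sG$ be locally free on a connected projective scheme $F$, and let $C$ run through the closed subschemes of dimension at most one.
\begin{enumerate}
\item[a.] $H^0(F,\sG)=\varprojlim H^0(C,\sG|_C)$, and $H^1(F,\sG)\to H^1(C,\sG|_C)$ is injective for some $C$.
\item[b.] If all $\sG|_C$ are trivial, so is $\sG$.
\item[c.] If $\sG$ is invertible and all $\sG|_C$ are torsion, then $\sG$ is torsion, of the same order as $\sG|_{F_\red}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $F$ in $\BP^N$, and let $\sK^\bullet$ be the Cousin complex of $\omega_{\BP^N}$, an injective resolution. By duality $H^i(\sG)^\vee=H^{N-i}({\rm Hom}(\sG,\sK^\bullet))$. For $j\geq N-1$ every map $\sG\to\sK^j$ factors through some $\sG|_C$. This gives a).

In b) we may restrict to connected $C$ through a fixed point $s$. By a), a basis of the fibre at $s$ lifts to global sections. They form a basis along every $C$.

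In c) a power of $\sG$ lies in $\Pic^0(F)$. By a), the map $\Pic^0(F)\to\Pic^0(C)$ has finite kernel for some $C$, so $\sG$ is torsion. If $\sN$ is the nilradical, the kernel of $\Pic(F)\to\Pic(F_\red)$ is $H^1(1+\sN)\cong H^1(\sN)$, which is torsion free.
\end{proof}

\begin{lemma}\label{bott}
Let $A$ be ample on a projective scheme $T$, let $\delta:\sO_T\to\sG$ be a $\C$-derivation into a coherent sheaf, and let $\nabla:A\to A\otimes\sG$ be a connection with respect to $\delta$. Assume that at each closed point the completed stalk of some power of $A$ has a horizontal generator. Then the horizontal global sections of the positive powers of $A$ have no common zero.
\end{lemma}
\begin{proof}
Extracting roots, we may take the formal generators in $A$ itself. We use induction on $d=\dim{\rm Supp}\,\sG$. Let $\sI$ be the radical ideal of a closed set $\Sigma\supset{\rm Supp}\,\sG$ of dimension $d$.

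Assume first that $\sI\sG=0$. The formal generators show that $\nabla$ takes values in the image of $\Omega_T\to\sG$, so we may assume that this map is surjective. On $\sI$ the map $\delta$ is $\sO_T$-linear. Put $\sG'=\delta(\sI)$ and $\sG''=\sG/\sG'$. Then $\sG''=\Omega_\Sigma/\sN$ for some $\sN$, and $A|_\Sigma$ has a connection with values in $\sG''$. Hence the class $d\log[A]\in H^1(\Sigma,\Omega_\Sigma)$ comes from $H^1(\Sigma,\sN)$.

Suppose $\sG''$ is non-zero at the generic point of a $d$-dimensional component of $\Sigma$. There $\sN$ has rank less than $d$, so $c_1(A)^d$ vanishes on a desingularization of this component. This contradicts ampleness, and the induction hypothesis applies to $\sG''$.

Given $x\in\Sigma$, we thus find a section $s$ of some $A^k$ with $s(x)\neq0$ and $\nabla s\in H^0(A^k\otimes\sG')$. For $j\gg0$, Serre vanishing gives $s'\in H^0(A^{jk}\otimes\sI)$ with $\nabla s'=\nabla(s^j)$. Then $s^j-s'$ is horizontal and non-zero at $x$. For $x\notin\Sigma$ use sections of $A^j\otimes\sI^2$.

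In general $\sI^j\sG=0$ for some $j$, and we make a second induction on $j$. The first case, applied to $\bar\delta:\sO_T\to\sG/\sI\sG$, gives a finite map $u:T\to\BP^N$, defined by sections of some $A^k$, such that $\bar\delta$ is $\sO_{\BP^N}$-linear. Put $T_1=\Spec\ker(u_*\bar\delta)$ and $A_1=\sO_{T_1}(1)$. On $(T_1,A_1)$ the maps $\delta$ and $\nabla$ take values in the direct image of $\sI\sG$. Since completion is exact, the $k$-th powers of the formal generators are defined on $T_1$. So the induction hypothesis applies on $T_1$.
\end{proof}

\begin{lemma}\label{glue}
Let $A$ be ample on a projective scheme $T$, let $p,q:C\to T$ be finite, and fix an isomorphism $p^*A\cong q^*A$. Call a section $s$ of $A^k$ invariant if $p^*s=q^*s$. Assume that each closed point lies in a finite set $F$ with $p^{-1}F=q^{-1}F$, such that some power of $A$ has an invariant generator on the completion along $F$. Then the invariant global sections of the positive powers of $A$ have no common zero.
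\end{lemma}
\begin{proof}
Suppose that the conclusion is known for a closed subscheme $C_0\subset C$. Then $C_0$-invariant sections define a finite map $u:T\to\BP^N$, and we let $T/C_0$ be the spectrum of the algebra of $C_0$-invariants in $u_*\sO_T$. Since completion is exact, the fibres of $T\to T/C_0$ are the classes of the relation generated by $C_0$, and powers of the formal generators descend. Thus we may replace $(T,A)$ by $(T/C_0,\sO(1))$.

If $C_0$ is defined by an ideal $\sJ$ of square zero, then on $T/C_0$ the difference $p^*-q^*$ is a connection with values in $p_*\sJ$. Lemma~\ref{bott} gives the conclusion for $C$. So we may assume that $C$ is reduced, and then that it is normal. High powers of sections on $T_\red$ lift to $T$, so we may also assume that $T$ is reduced.

We use induction on $d=\dim T$, the case $d=0$ being trivial. Let $\widetilde T$ be the normalization, and let $D\subset T$ and $\widetilde D\subset\widetilde T$ be the conductor schemes. A section on $T$ is a section on $\widetilde T\sqcup D$ whose two pullbacks to $\widetilde D$ agree. On each component of $C$, both $p$ and $q$ lift to $\widetilde T\sqcup D$. So we may replace $(T,C)$ by $(\widetilde T\sqcup D,\,C\sqcup\widetilde D)$. Now the $d$-dimensional parts $T_0\subset T$ and $C_0\subset C$ are open, closed and normal.

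We first treat $C_0$. Let $\widehat T$ be the total space of $A^{-1}|_{T_0}$ without the zero section. The equivalence relation generated by $C_0$ on $\widehat T$ has finite classes, since the invariant generators are constant on them. The class of a very general point is its fibre in the union $R\subset\widehat T\times\widehat T$ of the $(d+1)$-dimensional components of all iterates of the correspondence. Hence $R$ has finitely many components, and it is finite over $\widehat T$.

Take a section $s$ of a power of $A$ without zeros on $F$, and view it as a function on $\widehat T$. Its norm $x\mapsto\prod_{(x,y)\in R}s(y)$ is regular, because $\widehat T$ is normal. It is invariant, homogeneous on each component, and has no zeros over $F$. Taking powers to equalize the degrees, we obtain the conclusion for $C_0$.

After passing to $T/C_0$ we may discard $C_0$. The scheme theoretic image $T'$ of $p$ and $q$ then has dimension less than $d$, so the conclusion holds on $T'$. High powers of invariant sections on $T'$ extend to $T$, and sections vanishing on $T'$ are invariant.
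\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
The conditions are clearly necessary. By (B) the classes are closed. By Lemma~\ref{curves} c), condition (C) is equivalent to:
\begin{enumerate}
\item[(C$'$)] along each connected null closed set, some power of $L$ has a generator on the formal completion of $S$.
\end{enumerate}
The conditions (A), (B) and (C$'$) are inherited by pullbacks under projective morphisms. They also descend under a contraction along which $L$ descends, the last one by the theorem on formal functions. We use induction on $\dim S$.

\emph{Step I: nilpotents.} Let $S_0\subset S$ be defined by an ideal $\sI$ of square zero, and assume that $L|_{S_0}$ is semiample. Passing to a power, write $L|_{S_0}=g^*A$ for a contraction $g:S_0\to T$ and an ample $A$. The connecting maps $\nabla:A^k\to A^k\otimes R^1g_*\sI$ satisfy the Leibniz rule.

For $x\in T$, let $\sJ\subset\sO_S$ be the preimage of $\mathfrak m_x\sO_{S_0}$. By (C$'$), some completed stalk of a power $A^k$ at $x$ has a generator $e$ which lifts to $L^k$ modulo every $\sJ^j$. So $\nabla e$ maps to zero in $H^1(L^k\otimes\sI/(\sI\cap\sJ^j))$ for all $j$. By Artin--Rees and formal functions, $\nabla e=0$. Hence Lemma~\ref{bott} applies. The obstruction to lifting a horizontal section of $A^k$ to $S$ lies in $H^1(T,A^k\otimes g_*\sI)$, which is zero for $k\gg0$. So $L$ is semiample, and we may assume that $S$ is reduced.

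\emph{Step II: $S$ a normal variety.} If $L$ is big, we may write $L=A\otimes\sO(D)$ with $A$ ample and $D$ effective. By Fujita vanishing there is a $k>0$ with $H^1(A^k\otimes L^j)=0$ for all $j\geq0$. So the sections of $L^{k+j}|_{kD}$ lift to $S$. Since $L|_{kD}$ is semiample by induction, so is $L$.

If $L$ is not big, its nef reduction \cite{Nef} has positive dimensional fibres by (A). After modifying $S$, it is an equidimensional contraction onto a non-singular variety $T$. By (C$'$), $L$ is torsion on the general fibres, so it is $\Q$-linearly equivalent to a vertical divisor. Being nef, this divisor is a pullback from $T$, by Zariski's lemma. The induction hypothesis applies on $T$.

\emph{Step III: $S$ reduced.} Let $\widetilde S$ be the normalization, with conductor schemes $D\subset S$ and $\widetilde D\subset\widetilde S$. By Step II and induction, $L$ defines contractions $\widetilde S\sqcup D\to T$ and $\widetilde D\to C$. We get two finite maps $C\to T$, and invariant sections on $T$ are sections on $S$. A class in $S$ is closed and null, so it gives a finite set $F\subset T$ as in Lemma~\ref{glue}. The formal generator from (C$'$) descends to an invariant one along $F$. Lemma~\ref{glue} ends the proof.
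\end{proof}

\section{Periods and infinitesimal neighbourhoods}\label{per}

Until the end of Section~\ref{pf2} we fix $\nu\geq2$ and write $E=\sF^{(\nu)}$ and $\lambda=\lambda_\nu$.

\begin{proposition}\label{rigid}
Let $f:X\to S$ be a good family over a connected projective scheme of dimension one. If $E$ is trivial on the seminormalization of $S_\red$, then it is trivial on $S$.
\end{proposition}

We may assume that $r={\rm rk}\,E>0$. Multiplication and the trace $R^nf_*\omega_{X/S}\to\sO_S$ give a map $R^nf_*\omega_{X/S}^{[1-\nu]}\to E^\vee$, compatible with base change. By Serre duality on the fibres it is an isomorphism.

Let $C\to S$ be a connected reduced projective curve on which $E$ is trivial. Fix $s\in C$ and a general $t\in H^0(C,E)=E_s$. Let $U\subset X_C$ be the open set where $\omega$ is invertible and $t$ generates $\omega^\nu$. In the analytic topology, let $\BL\subset\omega^{[1-\nu]}$ be the extension by zero of the local system on $U$ spanned by $t^{(1-\nu)/\nu}$.

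\begin{claim}\label{surj}
The map $H^n(X_C,\BL)\to H^n(X_s,\omega_{X_s}^{[1-\nu]})=E_s^\vee$ is surjective.
\end{claim}
\begin{proof}
Let $\widetilde X=\Spec\bigoplus_{i=0}^{\nu-1}\omega^{[-i]}$ be the cyclic covering of $X_C$ defined by $t$. The group $\mu_\nu$ acts freely exactly over $U$. So $\BL\subset\omega^{[1-\nu]}$ is the eigenspace of $\C_{\widetilde X}\subset\sO_{\widetilde X}$ for a faithful character $\chi$.

For a projective scheme $Y$, the surjection $H^n(Y,\C)\to\gr H^n(Y,\C)$ factors functorially through $H^n(Y,\sO_Y)$ \cite{DB}. In the diagram
$$
\begin{array}{ccccc}
H^n(X_C,\BL)&\longrightarrow&H^n(X_C,\omega^{[1-\nu]})&\longrightarrow&\gr H^n(\widetilde X)_\chi\\
\downarrow&&\downarrow&&\downarrow\\
H^n(X_s,\BL)&\longrightarrow&E_s^\vee&\stackrel{b}{\longrightarrow}&\gr H^n(\widetilde X_s)_\chi
\end{array}
$$
both horizontal composites are therefore surjective. The middle vertical map is surjective, because $C$ is a curve and $E^\vee$ is trivial. So $H^n(X_C,\BL)$ maps onto the lower right corner. It remains to show that this corner has dimension at least $r$, for then $b$ is bijective.

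Let $\widetilde U\subset\widetilde X_s$ be the preimage of $U$, let $\Sigma$ be its singular locus, and let $\Sigma^\circ$ be its double crossing locus. One has $H^n(\widetilde X_s)_\chi=H^n_c(\widetilde U)_\chi$. Since $\gr H^i_c$ vanishes on varieties of dimension less than $i$, there is an exact sequence
$$
\gr H_c^{n-1}(\Sigma^\circ)\longrightarrow\gr H^n_c(\widetilde U\setminus\Sigma)\longrightarrow\gr H^n_c(\widetilde U)\longrightarrow0.
$$
So the dual of the last term is the space of logarithmic $n$-forms on $\widetilde U\setminus\Sigma$ with opposite residues along the two branches of $\Sigma^\circ$.

For $t'\in E_s$, the form $t'\cdot t^{(1-\nu)/\nu}$ is a section of $\omega_{\widetilde U}$. Hence it satisfies the residue condition, and it has character $\chi^{-1}$. It is non-zero for $t'\neq0$, since $t$ is general. To see that it is logarithmic, take a component of $X_s$ on which $t\neq0$. Choose a log resolution which also resolves the linear system $E_s$, with crepant boundary $B\leq1$. Then
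$$
{\rm div}(t)=-\nu B+\Phi+G,\qquad{\rm div}(t')\geq-\nu B+\Phi,
$$
where $\Phi\geq0$ is fixed and $G$ is a general member of a free system. So the divisor of our form is at least $-B-\frac{\nu-1}{\nu}G$. This has normal crossings and coefficients $\geq-1$, as required.
\end{proof}

Choose $\gamma_1,\ldots,\gamma_r\in H^n(X_C,\BL)$ mapping to a basis of $E_s^\vee$. Their images form a basis of $E^\vee$ along all of $C$, and the pairings of these images with $t$ are constants $c_i$.

Let $O\to S$ be a complex space with a lifting $O_\red\to C$, and let $\tau\in E(O)$ restrict to $t$ on $O_\red$. Sending $t^{(1-\nu)/\nu}$ to its unique lifting $\tau^{(1-\nu)/\nu}$ maps $\BL$ to $\omega_{X_O/O}^{[1-\nu]}$. So the $\gamma_i$ define a basis $\sigma_i(\tau)$ of $E^\vee$ over $O$. Put $p_i(\tau)=\langle\sigma_i(\tau),\tau\rangle$.

\begin{claim}\label{newton}
There is a unique such $\tau$ with $p_i(\tau)=c_i$ for all $i$.
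\end{claim}
\begin{proof}
The period $p_i(\tau)$ is the trace of the image of $\gamma_i$ under the map $\BL\to\omega_{X_O/O}$ given by $\tau^{1/\nu}$. If $\sI$ is an ideal of square zero and $\epsilon\in\sI E$, then $(\tau+\epsilon)^{1/\nu}=\tau^{1/\nu}+\frac1\nu\,\epsilon\,\tau^{(1-\nu)/\nu}$. Hence
$$
p_i(\tau+\epsilon)=p_i(\tau)+\tfrac1\nu\langle\sigma_i(\tau),\epsilon\rangle.
$$
So, locally, a solution modulo $\sI$ lifts to exactly one solution. The local solutions glue by uniqueness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
First let $C$ be the seminormalization. Apply Claim~\ref{newton} to the infinitesimal neighbourhoods of a point in $S_\red$. This gives a formal section of $E$ whose pullback to $C$ has periods $c_i$, and hence equals $t$. Thus a general $t$ descends to $S_\red$, and $E$ is trivial there. Now take $C=S_\red$ and $O=S$. The sections $\sigma_i(\tau)$ trivialize $E^\vee$, and they are algebraic by GAGA.
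\end{proof}

\section{Centres, sources and cusp forms}\label{src}

Let $f:X\to S$ be as in Theorem~\ref{T2}. By Fujino's semipositivity theorem for semi-log canonical families over curves \cite{F18}, all $\sF^{(k)}$ are nef. Hence $K_{X/S}$ is nef. Choose an even $m$ such that $\omega_{X/S}^{[m]}$ is the pullback of a relatively ample sheaf $\sO(1)$ on $X^c$. A section $t$ of $E$ gives a section $t^m$ of $\sO(\nu)$, and ``$t$ vanishes on $W$'' means $t^m|_W=0$.

We recall Koll\'ar's results \cite[4.37--4.45]{K13}. Let $(X^d,\Delta)$ be dlt, with $K_{X^d}+\Delta$ a pullback under a projective contraction $\pi$. The strata are $X^d$ and its log canonical centres. Their images are the centres, and the minimal strata over a centre are its sources. For a stratum $G$ write $G\to G^\sharp\to\pi(G)$ for the Stein factorization.
\begin{enumerate}
\item[(S1)] A source $(Z,\Delta_Z)$ of $W$ is dlt, and klt over the generic point of $W$. Two sources of $W$, also on crepant birational dlt models, are crepant birational over $W$, by a map respecting Poincar\'e residues up to sign.
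\item[(S2)] $\C(Z^\sharp)/\C(W)$ is Galois, and each element of the Galois group is induced by a crepant birational self-map of $(Z,\Delta_Z)$.
\item[(S3)] The centres of $(G,\Delta_G)\to G^\sharp$ are the components of the preimages of the centres of $\pi$. Their sources are sources for $\pi$.
\end{enumerate}

\begin{setup}\label{test}
A \emph{test pair} $(Y,V)$ consists of a non-singular projective variety $Y$ over $S$, such that $X_Y$ has klt generic fibre, and a non-singular prime divisor $V\subset Y$.

Every subvariety $V_0\subset S$ is the image of such a $V$ under a generically finite map. Indeed, take a component $S_1\supset V_0$ of $S_\red$, a log resolution of $V_0\times\{0\}$ in $S_1\times\BP^1$ and a divisor dominating $V_0$, and cut with general hyperplanes. By an alteration of $Y$, \'etale at the generic point of the new $V$, we can replace $\C(V)$ by any finite extension.

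The variety $X_Y$ is klt. The pair $(X_Y,X_V+X_H)$ is log canonical whenever $V+H$ is a reduced simple normal crossing divisor. Let $(X^d,\Delta)$ be a dlt model of $(X_Y,X_V)$, mapping to $X^c_Y$. We disregard the centre $X^c_Y$ itself. All other centres dominate $V$, and their sources $g:(Z,\Delta_Z)\to V$ are locally stable. Extending $\C(V)$, we always assume that the sources have connected fibres. The divisor
$$
J=K_{Z/V}+\Delta_Z=K_{X/S}|_Z
$$
is nef, and it is the pullback of a divisor on $Z^\sharp$ which is ample over $V$.

A local section $t$ of $E|_V$ has a residue $t|_Z\in g_*\sO_Z(\lfloor\nu J\rfloor)$. The sheaf of \emph{cusp forms} is $\sC_Z=g_*\sO_Z(\lfloor\nu J\rfloor-\lfloor\Delta_Z\rfloor)$. Let $g':Z'\to V$ be a log resolution of $Z$, with crepant boundary $B$. Then
\begin{equation}\label{cusp}
\sC_Z=g'_*\sO_{Z'}(\nu K_{Z'/V}+\lceil(\nu-1)B\rceil).
\end{equation}
In fact, cusp forms vanish on all log canonical centres. For $b<1$ one has $\lfloor\nu b\rfloor\leq\lceil(\nu-1)b\rceil$, with equality for $b=1-\frac1k$. All coefficients $b<1$ of $\Delta_Z$ have this form, because $\Delta$ is reduced.

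Let $E_W\subset\sC_Z$ consist of the residues of those sections which vanish on all centres strictly contained in $W$. We call $W$ \emph{visible} if $E_W\neq0$.
\end{setup}

\begin{lemma}\label{spec}
Let $(Y,V)$ be a test pair.
\begin{enumerate}
\item[a.] For general $v\in V$, the centres of $X_v$ are the fibres $W_v$, with sources $Z_v$, and $W_v$ is $\nu$-visible if and only if $W$ is visible. This includes the case where $V$ is a point.
\item[b.] Let $V$ be a curve, and let a source $Z$ be crepant birational over $V$ to $Z_0\times V$, with $(Z_0,\Delta_0)$ a general fibre. Then for every $v$ the pair $Z_0\times\{v\}$ is crepant birational to a source of $X_v$, compatibly with residues up to sign.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H_1,\ldots,H_k$ be coordinate hyperplanes at $v\in Y$. The components of $X_v$ are strata of $(X_Y,\sum X_{H_i})$, and adjunction induces the conductor on their normalizations. By (S1) and (S3), the centres of this pair over $v$, and their sources, are those of $X_v$.

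For a), restrict $X^d$ to a general curve transversal to $V$ at $v$. Visibility compares the ranks of the kernels of two restriction maps, and these ranks are generically constant.

For b), take a curve $H$ transversal to $V$ at $v$. By (S1), the source of $W$ for $(X_Y,X_V+X_H)$ is crepant birational to $Z_0\times V$ with the fibre over $v$ added to the boundary. This fibre is a source for the product. Apply (S1) and (S3).
\end{proof}

\begin{proposition}\label{filt}
Let $(Y,V)$ be a test pair.
\begin{enumerate}
\item[a.] $E_W$ is a direct factor of $\sC_Z$.
\item[b.] Locally on $V$, each section of $E_W$ is the residue of a section of $E|_V$ vanishing on all centres which do not contain $W$.
\item[c.] $E|_V$ has a filtration whose quotients are the $E_W$. In particular, a section is determined by its residues on the visible sources.
\end{enumerate}
\end{proposition}
\begin{proof}
For c), order the centres by dimension and filter by vanishing on the first $i$ of them. By b) the quotients are the $E_W$.

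For a) and b) we may assume $E_W\neq0$. We work over an affine open subset of $Y$, and choose a section $t$ of $E$ with $0\neq t|_Z\in E_W$. For any other section $t'$, the quotient $t'/t=t't^{m-1}/t^m$ is a function on $X_Y^c$, regular at the generic point of $W$. So $E_W$ lies in
$$
E'_W=\sC_Z\cap\C(W)\cdot t|_Z.
$$
Every cusp form is $\varphi\cdot t|_Z$ with $\varphi^m\in\C(Z^\sharp)$, hence with $\varphi\in\C(Z^\sharp)$. The self-maps in (S2) preserve $\sC_Z$. They multiply $t|_Z$ by constants, since $(t|_Z)^m$ comes from $W$ and $Z$ is projective. So averaging $\varphi$ over the Galois group projects $\sC_Z$ onto $E'_W$. It remains to realize each $\varphi\cdot t|_Z\in E'_W$ as in b).

Let $(X',B')$ be a crepant log resolution of $(X^d,\Delta)$, mapping to $X^c_Y$ by $\pi$, and let $D$ be the part of $B'$ with coefficient one. Blow up all strata of $D$ in order of increasing dimension. Afterwards each stratum has the same image under $\pi$ as one of the components containing it. Put
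$$
L=\nu K_{X'}+D+\lceil(\nu-1)B'\rceil.
$$
As in \eqref{cusp}, the sections of $L$ are those of $\nu(K_{X_Y}+X_V)$, which we identify with sections of $E$.

Let $D'$ be the sum of the components of $D$ whose image does not contain $W$, and $D''$ the sum of those with image $W$. Then $L''=L-D'-D''$ is the sum of $K_{X'}$, of a normal crossing boundary with reduced part $D-D'-D''$, and of the pullback $(\nu-1)(K_{X'}+B')$ of an ample divisor on $X^c_Y$. By the Ambro--Fujino theorem \cite[Theorem 6.3]{F11}, $H^1(\pi_*\sO(L''))=0$. By the same theorem, the support of any non-zero local section of $R^1\pi_*\sO(L'')$ contains the image of a stratum of $(X',D-D'-D'')$. No such image lies in $W$. Hence
$$
H^0(X',L-D')\longrightarrow H^0(D'',L-D')
$$
is surjective.

We check that $\varphi t$ defines a section on $D''$. The section $\varphi^mt^m$ of $\sO(\nu)$ is regular on the normalization of $W$. By (S3) it vanishes over all smaller centres. On a component $G$ of $D''$, the divisor of the rational section $\varphi t$ of $L|_G$ is
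$$
\tfrac1m\pi^*{\rm div}(\varphi^mt^m)+\big(D+\lceil(\nu-1)B'\rceil-\nu B'\big)|_G.
$$
It is integral, its coefficients exceed $-1$, and they are positive along $D'|_G$. So it is at least $D'|_G$. The components of the pairwise intersections of the divisors $G$ dominate $W$, so these sections agree there and glue. A lifting to $H^0(X',L-D')$ is the section required in b).
\end{proof}

\section{Positivity of cusp forms}\label{pos}

Throughout this section $g:(Z,\Delta_Z)\to V$ is a source as in Set-up~\ref{test}, with $\dim V>0$.

\begin{lemma}\label{lower}
Let $N$ be a divisor on $V$ such that $J-\epsilon g^*N$ is $\Q$-effective for some $\epsilon>0$. If $E_W\neq0$, then $c_1(E_W)-\epsilon'N$ is pseudo-effective for some $\epsilon'>0$.
\end{lemma}
\begin{proof}
Write $J\sim_\Q G+\epsilon g^*N$ with $G\geq0$. The divisor in \eqref{cusp} is $L=K_{Z'/V}+\Gamma+(\nu-1)J$, with $(Z',\Gamma)$ klt. Fix $0<\delta<1$ with $(Z',\Gamma+\delta G)$ klt. For $H$ ample on $V$ and any rational $\eta>0$, the divisor $(\nu-1-\delta)J+\eta g^*H$ is semiample. Hence
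$$
L-g'^*(\delta\epsilon N-\eta H)\sim_\Q K_{Z'/V}+\Gamma_\eta,\qquad(Z',\Gamma_\eta)\text{ klt}.
$$
Pass to a Bloch--Gieseker covering of $V$ in general position, on which $\delta\epsilon N-\eta H$ becomes integral. The direct image of the left hand side is then weakly positive \cite[Section 2.5]{V95}. So the determinants of its direct factors are pseudo-effective. Use Proposition~\ref{filt} a) and let $\eta$ tend to zero.
\end{proof}

\begin{lemma}\label{upper}
Assume that the fibres of $g$ over a Zariski dense set are crepant birational to one pair. Then all subsheaves of $\sC_Z$ have non-positive degree with respect to any polarization of $V$.
\end{lemma}
\begin{proof}
Let $V^\circ$ be a dense open set over which $(Z',B)$ is log smooth and $\sC_Z$ is locally free and commutes with base change. On the fibres over $V^\circ$ put $\|\sigma\|=\int|\sigma|^{2/\nu}$. This is a finite continuous function on the total space of $\sC_Z$, positive outside the zero section.

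Let $\sC_0$ be the space of cusp forms of the fixed pair. The crepant birational maps give isomorphisms $e_v$ from $\sC_0$ to fibres of $\sC_Z$. Let $\Sigma$ be a component, dominating $V$, of their Zariski closure in ${\rm Isom}(\sC_0,\sC_Z|_{V^\circ})$. We claim that all $e\in\Sigma$ preserve $\|\cdot\|$.

Fix $0\neq\sigma_0\in\sC_0$. Over a non-singular dense open subset of $\Sigma$, the $\nu$-th roots of $e(\sigma_0)$ define a smooth projective family $\widetilde Z_e$, of relative dimension $d$ say, with holomorphic $d$-forms $\omega_e$. For a dense set of $e$, the pair $(\widetilde Z_e,\omega_e)$ is birational to a fixed pair $(\widetilde Z_0,\omega_0)$.

Let $T_0$ be the smallest saturated Hodge substructure of $H^d(\widetilde Z_0,\Z)/{\rm torsion}$ containing $H^{d,0}$. With its cup product it is a birational invariant. So for these $e$ we get isometric Hodge embeddings $\iota:T_0\to H^d_{\rm prim}(\widetilde Z_e,\Z)$ with $\iota(\omega_0)=\omega_e$. They are integral Hodge classes of fixed norm. By \cite[Theorem 1.1]{CDK}, such classes are parametrized by an algebraic variety which is finite over the base. Hence, on a finite \'etale covering, there is a flat isometric $\iota$ for which the algebraic equation $\iota(\omega_0)=\omega_e$ holds on a dense set, and thus everywhere. Therefore $\|e(\sigma_0)\|=\|\sigma_0\|$, first generically and then on $\Sigma$ by continuity.

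Cutting $\Sigma$, we get a finite normal covering $V'\to V$ and, generically on $V'$, a trivialization $e$ of $\sC_Z$ preserving $\|\cdot\|$. Let $\sigma$ be a section of $\sC_Z$ near a general point of a prime divisor $\{y=0\}$ of $V$. Since $g$ is locally stable and $\sigma$ is a cusp form, $\|\sigma\|\cdot|y|^{2\delta-2}$ is locally integrable on $V$ for all $\delta>0$. Hence the $\sC_0$-valued rational function $e^{-1}(\sigma)$ has no pole over $\{y=0\}$. So in codimension one the pullback of $\sC_Z$ embeds in $\sC_0\otimes\sO_{V'}$.
\end{proof}

\begin{lemma}\label{crep}
Consider two projective locally stable pairs over a non-singular curve, with normal total spaces and relatively nef log canonical divisors. A birational map between them which is crepant over the generic point of the curve is crepant.
\end{lemma}
\begin{proof}
Add a fibre to both boundaries, and let $B_1$ and $B_2$ be the crepant boundaries on a common resolution. On the components of the first fibre, $B_1$ has coefficient one and $B_2$ has coefficient at most one. Since $B_2-B_1$ is nef over the first total space, the negativity lemma gives $B_1\geq B_2$ near that fibre. Exchange the two pairs.
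\end{proof}

\begin{lemma}\label{iso}
Let $C$ be a non-singular complex curve, $c\in C$, and $K\supset\C$ a field. Let $(\sZ,\Delta)\to C_K$ be projective and locally stable, with geometrically connected klt generic fibre and relatively $\Q$-trivial log canonical divisor. Assume that the geometric generic fibre is defined over $\overline K$. Then there is a finite \'etale covering $C'\to C$ of complex curves over which the pair is $K$-isomorphic to $(\sZ_c,\Delta_c)\times C'$.
\end{lemma}
\begin{proof}
For a klt Calabi--Yau pair $(F,\Delta_F)$, the group ${\rm Aut}^0(F,\Delta_F)$ is an abelian variety of dimension $h^1(\sO_F)$ \cite{Amb,Xu}. So the stabilizer of an ample sheaf in ${\rm Aut}(F,\Delta_F)$ is finite, and algebraically equivalent ample sheaves lie in one orbit.

Let $L$ be relatively ample on $\sZ$. It follows that over a finite covering $\Gamma$ of $C_{\overline K}$, the triple $(\sZ,\Delta,L)$ is generically isomorphic to a product $(F,\Delta_F,L_F)\times\Gamma$. By Lemma~\ref{crep} this birational map is crepant. A fibre of the product, added to the boundary, is the only log canonical place. So the map is an isomorphism in codimension one. As it respects the polarizations, it is an isomorphism.

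Hence the scheme of isomorphisms from $(\sZ_c,\Delta_c,L_c)$ to the fibres is finite and \'etale over $C_K$. Its component through the identity is geometrically connected and has a $K$-point over $c$. Pointed connected \'etale coverings of $C_{\overline K}$ are defined over $\C$ and have no automorphisms. So this component is $C'_K$ for a complex curve $C'$.
\end{proof}

\begin{proposition}\label{var}
There is a rational map $\psi$ on $V$, given by a linear system of class $N$ without fixed components, with:
\begin{enumerate}
\item[a.] $J-\epsilon g^*N$ is $\Q$-effective for some $\epsilon>0$.
\item[b.] Suppose that $\psi$ factors through a rational map whose general fibre $C$ is an irreducible curve. Then, over a finite covering of a dense open subset of $C$, the pair $(Z,\Delta_Z)$ is crepant birational to a product.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $R=Z^\sharp$ and $w:R\to V$. The map $w$ is equidimensional, with generically reduced fibres. By the canonical bundle formula, $J$ is $\Q$-linearly equivalent to the pullback of $K_{R/V}+B_R+M$, where $B_R\geq0$ is the discriminant. By \cite[Theorem 1.5]{BFMT} (see also \cite{HLS}), on a resolution of $R$ the moduli part is the pullback of an ample $\Q$-divisor under a surjection $\rho$ onto a projective variety. By \cite[Theorem 3.3]{Amb}, the family $(Z,\Delta_Z)\to R$ is generically isotrivial along the general fibres of $\rho$.

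Choose general pencils $x_1,\ldots,x_q$ in a very ample multiple of this divisor, generating the function field of the image of $\rho$. Represent $M$ by a small multiple of the sum of the divisors $\{x_i=a\}$, for $a\in\{0,1,\infty\}$. With $\Theta=B_R+M$, the pair $(R,\Theta)$ is log canonical, and its general fibre over $V$ is stable. Let $\psi_1$ be the moduli map, of class $N_1$. If $\rho$ is not constant on the general fibre of $w$, put $\psi=\psi_1$. Otherwise $\rho$ comes from a rational map $\psi_2$ on $V$, of class $N_2$, and we put $\psi=(\psi_1,\psi_2)$. In this case $M$ is vertical and equivalent to a positive multiple of $w^*N_2$.

a) Over an alteration $\tau:\bar V\to V$, the generic fibre of $(R,\Theta)$ extends to a stable family $(R^s,\Theta^s)$, pulled back from one of maximal variation. The relative log canonical divisor of a stable family of maximal variation with log canonical generic fibre is big (\cite{KP}, \cite[Section 2.5]{PX}). So, away from a subset of codimension two in $V$, some divisor $k(K_{R^s/\bar V}+\Theta^s)-\tau^*N_1$ has a non-zero section.

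By local stability, this section has at most logarithmic poles along all divisors lying over divisors of $\bar V$. Hence it is also a section of $k(K_{R/V}+\Theta^{\rm hor})-w^*N_1$ on the normalization of $R\times_V\bar V$. Its norm shows that $K_{R/V}+\Theta^{\rm hor}-\frac1kw^*N_1$ is $\Q$-effective. Adding the vertical part of $\Theta$ gives a).

b) Stable pairs have finite automorphism groups. After shrinking $C$ and taking a finite covering, we may therefore assume that $(R,\Theta)\times_VC=(R_c,\Theta_c)\times C$, with $c$ general. All components of $\Theta$ are then constant.

We show that $\rho$ is constant along the curves $\{z\}\times C$. This is clear if $\rho$ comes from $V$. Otherwise, the zeros and poles of $x_i$ are constant, so $x_i$ is the product of a function on $C$ and a non-constant function on $R_c$. The first factor is constant, since the divisor $\{x_i=1\}$ is.

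Put $K=\C(R_c)$, and let $\sZ\to C_K$ be the generic fibre of $Z\times_VC\to R_c$. The discriminant $B_c\times C$ does not dominate $R_c$, so $\sZ$ is locally stable over $C_K$. It is isotrivial, since $\rho$ is constant. By Lemma~\ref{iso}, after an \'etale base change, the pairs $Z\times_VC$ and $Z_c\times C$ are isomorphic over the generic point of $R_c\times C$. On a common resolution their crepant boundaries differ by the pullback of a $\Q$-Cartier divisor on $R_c\times C$. This divisor is the difference of the discriminants, hence zero.
\end{proof}

\section{The proof of Theorem~\ref{T2}}\label{pf2}

We verify the conditions of Theorem~\ref{T4} for $\lambda$. For a test pair, Proposition~\ref{filt} gives
\begin{equation}\label{sum}
c_1(\lambda|_V)=\sum_{W\text{ visible}}c_1(E_W).
\end{equation}
Write $\psi_W$ and $N_W$ for the data attached to the source of $W$ in Proposition~\ref{var}. By Lemma~\ref{lower}, the classes $c_1(E_W)-\epsilon N_W$ are pseudo-effective for visible $W$ and small $\epsilon>0$.

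\begin{claim}\label{null}
A subvariety $V_0\subset S$ is null if the $\nu$-visible sources over a Zariski dense subset of $V_0$ fall into finitely many crepant birational classes.
\end{claim}
\begin{proof}
Take a test pair for $V_0$. By Lemma~\ref{spec} a), Lemma~\ref{upper} applies to all visible sources. By \eqref{sum}, the nef sheaf $\lambda|_V$ has non-positive degree, so it is numerically trivial.
\end{proof}

\begin{claim}
Condition {\rm (A)} holds.
\end{claim}
\begin{proof}
Take a test pair for a subvariety on which $\lambda$ is not big. By \eqref{sum}, $\sum N_W$ is not big, so the map $(\psi_W)_W$ is not generically finite. It factors through a rational map whose general fibre is an irreducible curve. These curves are null, by Proposition~\ref{var} b), Lemma~\ref{spec} a) and Claim~\ref{null}.
\end{proof}

Call a linear isomorphism $\gamma:E_s\to E_{s'}$ \emph{admissible} if each $\nu$-visible source $Z$ of $X_s$ has a crepant birational map $\beta$ to a $\nu$-visible source $Z'$ of $X_{s'}$ with $\beta^*(\gamma(t)|_{Z'})=\pm t|_Z$ for all $t$, and if the same holds for $\gamma^{-1}$. Composites of admissible maps are admissible.

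The group of admissible automorphisms of $E_s$ is finite. Indeed, for a projective log canonical pair with semiample log canonical divisor, the crepant birational self-maps act on each space of pluricanonical forms of divisible degree through a finite group \cite[Theorem 1.1]{FG}. So for fixed $t$ there are only finitely many possibilities for the residues of $\gamma(t)$. By Proposition~\ref{filt} c) they determine $\gamma(t)$.

\begin{claim}\label{flat}
On the normalization of an irreducible null curve, $E$ has a flat connection with finite monodromy whose parallel transport is admissible.
\end{claim}
\begin{proof}
Take a test pair for the curve. By \eqref{sum} all $\psi_W$ are constant. By Proposition~\ref{var} b) and Lemma~\ref{crep}, after extending $\C(V)$, each visible source $Z$ is crepant birational to a product $Z_0\times V$. The residues embed $E|_V$ in the trivial sheaf
$$
\bigoplus_{W\text{ visible}}H^0\big(Z_0,\lfloor\nu(K_{Z_0}+\Delta_0)\rfloor\big)\otimes\sO_V.
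$$
As $E|_V$ has degree zero, it is a trivial subbundle. So its global sections have constant residues. By Lemma~\ref{spec} b) and (S3), each $Z_0\times\{v\}$ is a $\nu$-visible source of $X_v$.

Conversely, let $W'$ be a $\nu$-visible centre of $X_v$. Apply Proposition~\ref{filt} b) to a test pair for the point $v$. It gives $t\in E_v$ which is non-zero on $W'$ and vanishes on all centres not containing $W'$. Extend $t$ to a global section over $V$, and let $W$ be a minimal centre on which this section does not vanish. Then $W$ is visible, and the residue on $Z_0$ is a non-zero cusp form. Let $W''$ be the centre of $X_v$ with source $Z_0\times\{v\}$. Since $t$ does not vanish on $W''$, one has $W''\supset W'$. Since $t$ vanishes on all smaller centres, $W''=W'$.

So the identifications $E_v\cong E_{v'}$ are admissible. Finally, pass to a Galois closure of $V$ over the normalized curve. An inertia group acts trivially on one fibre of $E$, hence on all global sections. So the trivial connection descends.
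\end{proof}

In particular the classes of $\nu$-visible sources are constant along chains of null curves. With Claim~\ref{null} this gives (B).

Let $C\subset S$ be a connected null subscheme of dimension one, and let $s\in C$. The connections in Claim~\ref{flat} glue to a local system on $C$, which describes $E$ on the seminormalization of $C_\red$. Its monodromy group $G_C\subset{\rm Gl}(E_s)$ consists of admissible maps, so it is finite. By Proposition~\ref{rigid}, $E$ is trivial on the corresponding finite \'etale covering of the scheme $C$. Hence $\lambda|_C$ is torsion, which is (C). Theorem~\ref{T4} now gives part i) of Theorem~\ref{T2}, and part ii) follows from Claims~\ref{null} and~\ref{flat}.

For iii), let $F$ be a positive dimensional connected component of a reduced fibre of $S\to T$, and let $s\in F$. The groups $G_C$ increase with $C\subset F$ and lie in one finite group. So they equal a fixed group $G$ for all large $C$.

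Let $Q$ be a finite dimensional representation of ${\rm Gl}(E_s)$, and $Q(E)$ the associated sheaf. Taking $G$-invariants on the \'etale covering, we see that the image of $H^0(C,Q(E))\to Q$ is $Q^G$. By Lemma~\ref{curves} a), the map $H^0(F,Q(E))\to Q^G$ is surjective. It is injective because $F$ is reduced and connected. So the ring of functions on the frame bundle of $E|_F$ is the coordinate ring of ${\rm Gl}(E_s)/G$. This reduces the structure group of $E|_F$ to $G$, and $E$ is trivial on a finite \'etale covering of $F$.

By proper base change, the resulting covering of the fibre extends to a finite \'etale covering of $S\times_TU$, for an \'etale neighbourhood $U$ in $T$. By Proposition~\ref{rigid} and Lemma~\ref{curves} b), $E$ is trivial on all infinitesimal neighbourhoods of the fibre in this covering. By formal functions it is trivial after shrinking $U$. \qed

\section{The proof of Theorems~\ref{T1} and~\ref{T3}}\label{pf1}

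\begin{lemma}\label{good}\
\begin{enumerate}
\item[a.] A projective locally stable family over a non-singular variety is good if its generic fibre is geometrically connected and klt, and its canonical divisor is relatively semiample.
\item[b.] A flat projective family of semi-log canonical varieties over a Deligne--Mumford stack is good if it is good over a schematically dense open substack and becomes good after a proper surjective base change.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Condition (a) holds over reduced bases \cite[Chapter 3]{K23}. Over a curve meeting the klt locus the total space is klt. There $R^1f_*\omega^{[k]}$ is torsion free for $k\geq1$, by \cite[Theorem 6.3]{F11} on a log resolution. So the plurigenera are constant, and (b) follows.

b) For each $k$, condition (a) is represented by a locally closed decomposition of the base, namely the hull decomposition \cite[Chapters 3 and 9]{K23}. The proper surjection factors through it, so it is a surjective closed immersion. It contains a schematically dense open substack, so it is an isomorphism. The same argument gives (b), using the flattening stratification of the cokernel of the first map in a complex computing $Rf_*\omega^{[k]}$. Then (c) can be checked on the fibres.
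\end{proof}

\subsection*{A proper family}
As in \cite{KX} and \cite{B22}, we add a divisor with a small coefficient. By boundedness there is a $k$ such that, for all $(F,L)$ parametrized by $P$, the torsion of the N\'eron--Severi group of $F$ is killed by $k$, and all sheaves numerically equivalent to $L^k$ are very ample without higher cohomology.

Let $\sD$ be the stack of families $X\to T$ with a relative effective Cartier divisor $A$ such that, \'etale locally on $T$, $A$ is fibrewise algebraically equivalent to $L^k$ for some $(X,L)$ parametrized by $P$. It is algebraic and of finite type, by the Hilbert scheme construction. For a given family $(X\to T,L)$, the space $D_T\to T$ of all such $A$ depends only on the numerical class of $L$. It is a bundle of projective spaces over a torsor under the abelian scheme $\Pic^0_{X/T}$, hence a smooth contraction.

For small rational $\epsilon>0$ all pairs $(F,\epsilon A)$ are klt and stable. So $\sD$ maps fully faithfully to Koll\'ar's stack $\sK_\epsilon$ of stable pairs with the corresponding volumes. This is a proper Deligne--Mumford quotient stack with projective coarse space \cite[Chapter 8]{K23}. By Zariski's main theorem \cite[16.5]{LMB}, $\sD$ is open and schematically dense in a stack $\oD_\epsilon$ which is finite over $\sK_\epsilon$.

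\begin{claim}
For small $\epsilon$ the family of varieties over $\oD_\epsilon$ is good.
\end{claim}
\begin{proof}
Fix one value $\epsilon_0$. Let $Y$ be a non-singular projective alteration of one of the finitely many components of $\oD_{\epsilon_0}$. The total space over $Y$ is klt; take a small $\Q$-factorialization $X_1$. Its generic fibre has semiample canonical divisor. By \cite{HX}, a $K$-minimal model program over $Y$ ends with a good minimal model $X_2\to X^c$. For small $\epsilon$ its steps are also $(K+\epsilon A)$-negative.

Let $X_3$ be the canonical model of the klt pair $(X_2,\epsilon A)$ over $X^c$ \cite{BCHM}. It is independent of $\epsilon$, since $K$ is trivial over $X^c$. On $X_3$ the divisor $K$ is $\Q$-Cartier and semiample over $Y$, and $K+\epsilon A$ is ample over $Y$ for small $\epsilon$. These steps preserve local stability and do not change the generic fibre. So $(X_3,\epsilon A)\to Y$ is stable, and $X_3\to Y$ is good by Lemma~\ref{good} a). The resulting maps $Y\to\sK_\epsilon$ cover the image of $\oD_\epsilon$. Apply Lemma~\ref{good} b).
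\end{proof}

Fix such an $\epsilon$ and write $\oD=\oD_\epsilon$. By \cite{KV} there is a finite flat surjection $S\to\oD$ from a projective scheme. Theorem~\ref{T2} applies to $S$. Taking norms, we see that $\lambda_\nu$ is semiample on $\oD$ for $\nu\geq2$. Let $\phi_\nu:\oD\to\overline P_\nu$ be the contraction which it defines.

\begin{claim}\label{open}
If $\sF^{(\nu)}\neq0$, then $\sD$ is the preimage under $\phi_\nu$ of a schematically dense open subscheme isomorphic to $P$.
\end{claim}
\begin{proof}
For a point $(F,L)$ of $P$, let $\Phi_{F,L}\subset\sD$ be the image of the space of divisors $A$ on $F$. These sets partition $\sD$, they are closed in $\oD$, and $\phi_\nu$ contracts them.

Let $C$ be an irreducible contracted curve meeting $\sD$. A smooth fibre is its own source, and it is $\nu$-visible. By Theorem~\ref{T2} ii), the fibres over $C\cap\sD$ are birational to one of them, say $F$. They are therefore isomorphic to $F$ in codimension one. Such a fibre $(F',L')$ is determined by the numerical class of the transform of $L'$ on $F$. So $C\cap\sD$ meets only countably many of the sets $\Phi_{F',L'}$, and $C$ lies in one of them. As the fibres of $\phi_\nu$ are connected, each $\Phi_{F,L}$ is a whole fibre.

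Thus $\sD$ is the preimage of a schematically dense open subscheme $P'$. The moduli map $\sD\to P$ factors through the contraction $\sD\to P'$. Conversely, for any family $(X\to T,L)$, the map $D_T\to P'$ factors through the contraction $D_T\to T$. This natural transformation induces a morphism $P\to P'$, inverse to $P'\to P$.
\end{proof}

A $\nu$-visible centre is $j\nu$-visible for all $j\geq1$. By Theorem~\ref{T2} ii), $\phi_\nu$ therefore factors through $\phi_{j\nu}$. Each $\phi_\nu$ defines a closed equivalence relation on the coarse space of $\oD$. Choose $m_0$ for which this relation is minimal, and put $\phi=\phi_{m_0}$ and $\overline P=\overline P_{m_0}$. Then $\phi_{jm_0}=\phi$ for all $j$, and every $\phi_\nu$ factors through $\phi$. With Claim~\ref{open} this gives iii) and iv) in Theorem~\ref{T1}.

\subsection*{Descent of the direct images}
Let $m\geq2$ be such that $\omega^{[m]}$ is invertible and relatively generated over $\oD$. The algebra $\bigoplus\sF^{(\nu)}$ is finitely generated. Choose $N>m$ such that $\sF^{(2)},\ldots,\sF^{(N)}$ generate it in all degrees $\geq2$. Let $\Fr\to\oD$ be the product of their frame bundles, a torsor under a product $G$ of general linear groups. Let $\sA$ be the direct image of $\sO_{\Fr}$ on $\overline P$, so that $\sA^G=\sO_{\overline P}$. Define
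$$
Q=\Spec_{\overline P}\,\sA,\qquad\oP=[Q/G].
$$

Apply Theorem~\ref{T2} iii) to $S\to\overline P$. Each point of $\overline P$ has an affine \'etale neighbourhood $U$ and a finite flat surjection $S'\to\oD_U$ on which $\Fr$ is trivial. The scheme $U'=\Spec\,H^0(S',\sO)$ is finite over $U$. Characteristic polynomials for $S'\times G\to\Fr_U$ show that $\sO(U'\times G)$ is integral over $\sA(U)$. By the Artin--Tate lemma $Q$ is of finite type, and $U'\times G\to Q_U$ is finite, surjective and equivariant.

It follows that $\Fr\to Q$ is a contraction, and that $G$ acts on $Q$ with finite stabilizers. So all points of $Q$ are stable and the action is proper \cite[Chapters 1 and 2]{GIT}. Hence $\oP$ is a proper Deligne--Mumford stack with coarse space $\overline P$, and $\oD\to\oP$ is a contraction.

By construction $\sF^{(2)},\ldots,\sF^{(N)}$ descend to $\oP$. For $\nu>N$ the sheaf $\sF^{(\nu)}$ is a quotient of a sum of their tensor products, and $\sF^{(1)}$ is a subbundle of ${\mathcal H}om(\sF^{(m)},\sF^{(m+1)})$. This gives equivariant maps from $\Fr$ to Grassmann varieties. They are constant on the fibres of $\Fr\to Q$, since $\lambda_\nu$ is numerically trivial there. For $\nu=1$ this holds because $\sF^{(1)}$ is nef and, on those fibres, a subbundle of a trivial sheaf. So all $\sF^{(\nu)}$ descend. Pullback under a contraction is fully faithful on locally free sheaves, so the multiplication descends too. Nefness and finite generation can be checked on $\oD$.

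\subsection*{Naturality}
Let $(X\to T,L)$ be a family, with frame bundle $\Fr_T$. The equivariant map $\Fr_T\times_TD_T\to Q$ factors through $\Fr_T$, because $Q$ is affine over $\overline P$. This is i).

In ii), the moduli map extends to $C\to\overline P$. The remaining assertions say that certain functions on the frame bundle of the sheaves $h_*\omega_{S/C}^\nu$ are regular, and that certain isomorphisms over $T$ extend to $C$. Both can be checked after a finite covering of $C$. So we may assume that the family comes generically from a morphism $C\to\oD$. The pullback of $h$ and the family induced from $\oD$ are both locally stable. For each of them, the $\nu$-th direct image at $c\in C$ consists of the $\nu$-canonical forms which are regular on the generic fibre and have at most logarithmic poles along all divisors over $c$. So the direct images agree, which proves ii).

In v) we may again assume that $C$ maps to $\oD$. By Lemma~\ref{crep} and (S1), the two good families over $C$ have the same sources at each point. Every centre of a given fibre is $jm_0$-visible for large and divisible $j$, since $\sO(1)$ is ample on its canonical model. As $\phi_{jm_0}=\phi$, part v) follows from Theorem~\ref{T2} ii). This completes the proof of Theorem~\ref{T1}. \qed

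\begin{proof}[Proof of Theorem~\ref{T3}]
By Lemma~\ref{good}, the universal family over the closure of the moduli stack of canonically polarized manifolds is good. As above, a finite flat covering and Theorem~\ref{T2} show that $\lambda_\nu$ is semiample for $\nu\geq2$.

Let $(R,D)$ be a component of the normalization of a stable $n$-fold, with its conductor. Let $J$ be the pullback of $K_R+D$ to a log resolution $Z'$. By \cite[Theorem 1.3]{HMX}, $|\lfloor m_1J\rfloor|$ is birational for some $m_1=m_1(n)$. We may assume that its moving part $M$ is free. Let $\nu\geq\nu_0(n)=nm_1+2$ and $a=\nu-1-nm_1$. By Kawamata--Viehweg vanishing, $h^0(K_{Z'}+\lceil aJ\rceil+jM)$ is a polynomial of degree $n$ in $j\geq0$. So it is non-zero for some $j\leq n$, and hence $H^0(K_{Z'}+\lceil(\nu-1)J\rceil)\neq0$.

By \eqref{cusp} this is a non-zero cusp form. It vanishes along $D$, so it extends by zero to the stable variety. Thus every component is $\nu$-visible.

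Along a null curve, Theorem~\ref{T2} ii) now leaves finitely many crepant birational classes for the pairs $(R,D)$. As $K_R+D$ is ample, these are finitely many isomorphism classes. The number of components is bounded. A stable variety is determined by its normalization and a gluing involution, which is an automorphism of a stable pair \cite[Chapter 5]{K13}. So only finitely many stable varieties occur along the curve. Hence $\overline M_h$ contains no null curve, and $\lambda_\nu$ is ample.
\end{proof}

\end{document}
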